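\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Alexandrov spaces with\\ maximal number of mutually critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonnegatively curved $n$-dimensional Alexandrov space has at most $2^n$ mutually critical points. We classify the spaces that attain this bound, extending Lebedeva's theorem on extremal points. We also bound the number of disjoint extremal subsets by $\exp O(n\log^2n)$, and the number of conjugacy classes of maximal finite subgroups of a crystallographic group by $\exp O(n\log\log n)$.
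\end{abstract}

\section{Introduction}

A point of an Alexandrov space is \emph{extremal} if it is critical for the distance function from every other point. Perelman \cite{Per} showed that a nonnegatively curved space of dimension $n$ has at most $2^n$ such points. He adapted the solution by Danzer and Gr\"unbaum \cite{DG} of Erd\H os's problem on non-obtuse sets. Lebedeva \cite{L} classified the spaces with exactly $2^n$ extremal points, which she called \emph{$n$-boxes}: they are quotients of $\RR^n$ by certain crystallographic groups.

Extremality forces a point to be singular. In this paper we show that rigidity persists when each point is critical only for the other points of the collection.

\begin{definition}
A subset $X$ of a nonnegatively curved Alexandrov space $A$ is \emph{mutually critical} if $q$ is a critical point of $\dist_p$ for all distinct $p,q\in X$. By hinge comparison and the first variation formula, this is equivalent to
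\begin{equation}\label{crit}
|px|^2\le |pq|^2+|qx|^2\qquad\text{for all }p,q\in X,\ x\in A.
\end{equation}
If $|X|=2^n$, where $n=\dim A$, we call $(A,X)$ a \emph{weak $n$-box}.
\end{definition}

\begin{theorem}\label{main}
A mutually critical set $X$ in a nonnegatively curved $n$-dimensional Alexandrov space $A$ has at most $2^n$ points. Equality holds if and only if $(A,X)$ is isometric to $(\RR^n/\Gamma,\Lambda/\Gamma)$, where $\Lambda$ is a lattice and $\Gamma$ is a discrete group of isometries such that
\[\Gamma p=p+2\Lambda\qquad\text{for every }p\in\Lambda.\]
In this case, in a suitable basis of $\Lambda$, the group $\Gamma$ is a subgroup of the group generated by reflections in the facets of the unit cube.
\end{theorem}

The two main theorems of \cite{L} correspond to the case when all points of $X$ are extremal. The new examples include every flat torus, marked at its half-periods, as well as flat cylinders and Klein bottles. In particular, a closed $n$-manifold of nonnegative sectional curvature with $2^n$ mutually critical points is flat.

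One can also replace extremal points by extremal subsets \cite{PP}. Fujioka \cite{F} proved that their number is at most some constant $C(n)$, obtained by compactness. For disjoint subsets we get a nearly exponential bound. Throughout, $C$ denotes absolute constants and $\log$ is the natural logarithm.

\begin{theorem}\label{subsets}
A compact nonnegatively curved $n$-dimensional Alexandrov space has at most $\exp(Cn\log^2(n+1))$ pairwise disjoint nonempty extremal subsets.
\end{theorem}

\begin{corollary}\label{betti}
If $M$ is a closed $n$-manifold of nonnegative sectional curvature, then $b_1(M;\ZZ_2)\le Cn\log^2(n+1)$.
\end{corollary}

Gromov's theorem \cite{G} bounds all Betti numbers in terms of $n$, but I do not know of an earlier polynomial bound for this one.

For a crystallographic group $\Gamma$ acting on $\RR^n$, let $M(\Gamma)$ be the number of conjugacy classes of its maximal finite subgroups. Lebedeva \cite{L} conjectured that $M(\Gamma)\le2^n$, and this is listed as open in the recent book \cite{KLP}. We do not prove the conjecture. We obtain the following estimate.

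\begin{theorem}\label{groups}
Let $d\le n$ be the largest dimension of an irreducible constituent of the rational holonomy representation of $\Gamma$. Then
\[M(\Gamma)\le\bigl(\log(d+2)\bigr)^{Cn}.\]
If the holonomy group is abelian, then $M(\Gamma)\le 2^n$.
\end{theorem}

\paragraph{Structure of the paper.}
Subsection~\ref{upper} contains the volume argument, and Section~\ref{prelim} lists the results we quote. Theorem~\ref{main} is proved in three steps. Section~\ref{poly} shows that a weak box is polyhedral, following \cite{L}. Section~\ref{orbi} shows that it is a flat orbifold, and Section~\ref{lattice} finds the lattice. These two steps use different arguments from those of \cite{L}; in the last one, the stabilizers of the marked points may now be trivial. Sections~\ref{sec:subsets} and \ref{sec:groups} prove Theorems~\ref{subsets} and \ref{groups}, and they do not depend on Sections 2--5.

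\subsection{The upper estimate}\label{upper}

The argument of this subsection is that of \cite{DG,Per}. We assume that $A$ is compact; the noncompact case is treated at the end of Section~\ref{lattice}.

Put $h_p=\dist_p^2$. If $z$ lies on a geodesic $[px]$ and $|pz|=\lambda|px|$, we call $z$ a \emph{$\lambda$-point} of $[px]$. By comparison, for every $q$,
\begin{equation}\label{comp}
h_q(z)-h_p(z)\ge(1-\lambda)|pq|^2+\lambda\bigl(h_q(x)-h_p(x)\bigr).
\end{equation}
For fixed $p$ and $\lambda$, the map $z\mapsto x$ is $\lambda^{-1}$-Lipschitz.

Let $X$ be a finite mutually critical set. For $p\in X$, let $V_p$ be its Voronoi cell, and let $U_p$ be the open set of points strictly closer to $p$ than to the rest of $X$. Since geodesics do not branch, $V_p$ is the closure of $U_p$. By \eqref{crit} and \eqref{comp}, for $\lambda<\frac12$ all $\lambda$-points of geodesics from $p$ lie in $U_p$. Hence $\vol U_p\ge2^{-n}\vol A$, and $|X|\le2^n$.

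Suppose $|X|=2^n$. Then these $\lambda$-points have full measure in $U_p$, and the sets $U_p$ together have full measure in $A$. The set of midpoints of geodesics from $p$ is closed, contains these $\lambda$-points, and lies in $V_p$. This gives the following.

\begin{corollary}\label{doubling}
In a compact weak $n$-box, $V_p$ is the set of midpoints of geodesics from $p$. The map $\varphi_p\colon V_p\to A$ that sends the midpoint of $[px]$ to $x$ is onto and $2$-Lipschitz, and it multiplies volumes by exactly $2^n$.
\end{corollary}

\section{Preliminary statements}\label{prelim}

Put $f_p=\frac12h_p$, and let $\Phi^t$ be the gradient flow of $f_p$; this map is $e^t$-Lipschitz. A function is \emph{$1$-affine} on an open set if its second derivative equals $1$ along every unit-speed geodesic in this set, and the same holds in the doubling. The first two statements are from \cite[Section 2.2]{L}. The second rests on the splitting theorem of Alexander and Bishop \cite{AB}.

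\begin{proposition}\label{volaff}
If $\Omega$ is open and $\vol\Phi^t(\Omega)=e^{nt}\vol\Omega$ for some $t>0$, then $f_p$ is $1$-affine in $\Omega$.
\end{proposition}

\begin{proposition}\label{split}
Suppose that finitely many functions $f_p$ are $1$-affine near $z$. Then a neighborhood of $z$ is isometric to an open subset of $\RR^k\times K$, where $K$ is a Euclidean cone with vertex $o$. Each $f_p$ becomes $\frac12\dist_{\tilde p}^2$, up to an additive constant, and the points $\tilde p$ affinely span $\RR^k\times\{o\}$.
\end{proposition}

\begin{proposition}[\cite{LP}]\label{polychar}
A compact length space is polyhedral if every point has a conic neighborhood, that is, a neighborhood isometric to a neighborhood of the vertex of a Euclidean cone, with the point going to the vertex.
\end{proposition}

\begin{proposition}[{\cite[Section 2.4]{L}}]\label{orbichar}
Let $A$ be a polyhedral $n$-dimensional Alexandrov space. Suppose that the total angle at each face of codimension $2$ is of the form $2\pi/k$ for interior faces and $\pi/k$ for boundary faces, with $k$ a positive integer. Then $A=\RR^n/\Gamma$ for a discrete group of isometries $\Gamma$.
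\end{proposition}

\section{Weak boxes are polyhedral}\label{poly}

In this section and the next, $(A,X)$ is a compact weak $n$-box. Put $O_p=\varphi_p(U_p)$, and note that $V_p\subset O_p$.

\begin{lemma}\label{open}
The set $O_p$ is open, and $f_p$ is $1$-affine on it. The map $\varphi_p\colon U_p\to O_p$ is a bijection and locally a homothety with coefficient $2$.
\end{lemma}

\begin{proof}
Suppose that the midpoint of $[px]$ lies in $U_p$ and $x\ne p$. Points of $[px]$ slightly beyond the midpoint also lie in $U_p$, so by Corollary~\ref{doubling} the geodesic extends past $x$. Therefore $[px]$ is unique, $O_p$ is open, and $\varphi_p|_{U_p}$ is injective.

For the same reason, every point of $O_p$ has a neighborhood $\Omega$ such that all geodesics from $p$ to $\Omega$ extend by a fixed factor $e^t\in(1,2)$. Thus $\Omega=\Phi^{\log2-t}(Y)$ for some $Y\subset V_p$. Since $\Phi^{\log 2}=\varphi_p$ on $V_p$,
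\[2^n\vol Y=\vol\Phi^t(\Omega)\le e^{nt}\vol\Omega\le2^n\vol Y.\]
By Proposition~\ref{volaff}, $f_p$ is $1$-affine in $\Omega$. By Proposition~\ref{split}, its flow acts in $O_p$ by local homotheties.
\end{proof}

\begin{theorem}
The space $A$ is polyhedral.
\end{theorem}

\begin{proof}
We use the moving argument of \cite{L}. Put $J(z)=\{p\in X:z\in V_p\}$. By Proposition~\ref{polychar}, it is enough to show that every point has a conic neighborhood. Otherwise choose a point $z$ without one, with $J=J(z)$ as large as possible.

Apply Proposition~\ref{split} to the functions $f_p$, $p\in J$, and write $z=(y,\xi)\in\RR^k\times K$. By our assumption, $\xi\ne o$. Move $\xi$ away from $o$ along its ray, at unit speed. The moving point stays equidistant from $J$, and its small neighborhoods stay homothetic to those of $z$. The functions $f_p$, $p\in J$, increase quadratically in time.

At any point to which all points of $J$ are nearest, Proposition~\ref{split} applies again, so the motion can be continued through that point. As $A$ is bounded, we reach a point $z'$ with $J(z')\supsetneq J$. It has no conic neighborhood, which contradicts the choice of $z$.
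\end{proof}

The cells $V_p$ are locally cut out by the nonconstant affine functions $f_p-f_q$, so they are subcomplexes of a triangulation of $A$. The open $n$-simplices of $V_p$ lie in $U_p$, where $\varphi_p$ is locally a homothety. Thus $\varphi_p$ is piecewise linear. After subdividing, it is simplicial, a homothety on each simplex, and bijective on the set of $n$-simplices.

\section{Weak boxes are flat orbifolds}\label{orbi}

By Proposition~\ref{orbichar}, the next theorem implies that $A=\RR^n/\Gamma$.

\begin{theorem}
The total angle at a face of codimension $2$ is $\pi$ or $2\pi$ for interior faces, and $\pi/2$ or $\pi$ for boundary faces.
\end{theorem}

\begin{proof}
Let $B$ be the set of points with tangent cone $\RR^{n-2}\times N$, where $N$ is a two-dimensional cone not on this list. Such a cone $N$ contains no line. Suppose $B\neq\emptyset$. By Lemma~\ref{open},
\[\sum_{p\in X}\vol_{n-2}(B\cap O_p)=2^{n-2}\sum_{p\in X}\vol_{n-2}(B\cap U_p)\le2^{n-2}\vol_{n-2}B.\]
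Since $|X|=2^n$, a set of points $x\in B$ of positive measure is missed by some $O_p$. Choose such an $x$ generically, so that its preimages under all the maps $\varphi_p$ lie in open $(n-2)$-simplices. Among the points $p$ with $x\notin O_p$, choose one nearest to $x$.

Let $z\in\varphi_p^{-1}(x)$, and let $\tau$ be the open simplex containing $z$. Since $z\notin U_p$, we have $\tau\subset V_q$ for some $q\ne p$. For $y\in\tau$, equality holds in \eqref{comp} and in \eqref{crit}, which gives
\begin{equation}\label{pyth}
h_q(\varphi_p(y))=4h_p(y)-|pq|^2.
\end{equation}
In particular $|qx|<|px|$, so $x\in O_q$. Hence either $x=q$, or $[qx]$ extends past $x$ and determines a line in $T_x$. In both cases the gradient of $h_q$ at $x$ is tangent to $\varphi_p(\tau)$.

Write $T_z=\RR^{n-2}\times N'$, with the first factor tangent to $\tau$. As $h_p=h_q$ on $\tau$, we have $\log_zp=(a,u_p)$ and $\log_zq=(a,u_q)$ with $|u_p|=|u_q|$. Differentiating \eqref{pyth} along $\tau$ gives $|qx|=2|a|$. Then \eqref{pyth} at $z$ gives $|pq|=2|u_p|$. By hinge comparison, $|pq|$ is at most the distance from $u_p$ to $u_q$ in $N'$. So $u_q$ is opposite to $u_p$.

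It follows that $q$ is unique, that $N'$ is a plane or a half-plane, and that $V_p$ occupies the half of $N'$ closer to $u_p$. This is a sector of angle $\pi$, or a sector of angle $\pi/2$ with one side in $\partial A$. In the latter case Lemma~\ref{open} shows that $x\in\partial A$.

The total angle at $x$ is the sum of the angles of these sectors over all $z\in\varphi_p^{-1}(x)$. For an interior point it is a multiple of $\pi$ not exceeding $2\pi$. For a boundary point it is a multiple of $\pi/2$ not exceeding $\pi$. Thus $x\notin B$, a contradiction.
\end{proof}

\section{The marked points form a lattice}\label{lattice}

Now $A=\RR^n/\Gamma$. Denote the projection by $x\mapsto\bar x$, and let $S$ be the preimage of $X$. For $p\in S$, let $V_p$ and $D_p$ be its Voronoi cells with respect to $S$ and $\Gamma p$. Lifting Corollary~\ref{doubling}, we get
\begin{equation}\label{VD}
D_p-p=2(V_p-p).
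\end{equation}
A vector $w$ is an \emph{edge at $p$} if $p+w\in S$ and $Q(p,w)=V_p\cap V_{p+w}$ is a facet of $V_p$. The points of $S$ whose cells contain a given face of codimension $2$ are the vertices of a plane convex polygon inscribed in a circle. We call it simply a \emph{polygon}; its sides are edges.

\subsection{Edges and polygons}

\begin{lemma}\label{edges}
If $w$ is an edge at $p$, then so is $-w$, and $p+2w\in\Gamma p$. The point $p+w/2$ lies in the relative interior of $Q(p,w)$. The points of $\Gamma(p+w)$ nearest to $p$ are exactly $p\pm w$.
\end{lemma}

\begin{proof}
By \eqref{VD}, $2Q(p,w)-p$ is a facet of $D_p$, and the cell across it is $D_{p+2w}$. Applying \eqref{VD} at $p+2w$, we get $Q(p+w,w)=Q(p,w)+w$. Interchanging $p$ and $p+w$, we see that $-w$ is an edge at $p$, with $Q(p,-w)=Q(p,w)-w$.

Hence $V_p$ is symmetric about $p$, and $Q(p,w)$ is symmetric about $p+w/2$. So $p+w$ lies in the relative interior of a facet of $D_p$, and its nearest points in $\Gamma p$ are exactly $p$ and $p+2w$. Interchanging the two points again gives the last assertion.
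\end{proof}

\begin{lemma}\label{polygons}
Every polygon is an acute triangle or a rectangle. Its translates by differences of its vertices are also polygons.
\end{lemma}

\begin{proof}
Let $q,p,r$ be consecutive vertices of a polygon. Take $z$ in the corresponding face, and put $x=2z-q\in D_q$. The angle $qrx$ is right, and by \eqref{crit},
\[|q-r|^2+|r-x|^2=|\bar q\bar x|^2\le|\bar q\bar r|^2+|r-x|^2.\]
So $|q-r|=|\bar q\bar r|$. Using \eqref{crit} again, we get $|q-r|^2\le|q-p|^2+|p-r|^2$. Thus no angle is obtuse, and the polygon is a triangle or a rectangle. A right triangle is impossible, because by Lemma~\ref{edges} the midpoint of an edge has only two nearest points in $S$.

Now let $\Delta$ be a polygon with vertex $p$, and let $\Delta'$ be the polygon of $\Gamma p$ dual to the corresponding face of $D_p$. By \eqref{VD}, the two sides at each vertex of $\Delta'$ are twice the sides of a polygon of $S$ at that vertex. So $\Delta'$ has no obtuse angle. It is not a right triangle, since its acute vertex would give a right triangle for $S$. Hence $\Delta'=2\Delta-p$. For a vertex $q$ of $\Delta$, the polygon of $S$ obtained at the vertex $2q-p$ of $\Delta'$ is $\Delta+(q-p)$.
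\end{proof}

Let $\mathcal E(p,w)$ consist of $\pm w$ and the side vectors, with both signs, of all polygons with side $[p,p+w]$. These vectors span $\RR^n$, because $Q(p,w)$ is bounded. If $r\in\mathcal E(p,w)$, then by Lemma~\ref{polygons} both $w$ and $r$ are edges at every point of $p+\ZZ w+\ZZ r$. In particular, $p+2w+r\in\Gamma(p+r)$.

\begin{lemma}\label{linear}
Let $\gamma\in\Gamma$ have linear part $\rho$. If $\gamma p=p$, then $\rho r=\pm r$ for all edges $r$ at $p$. If $\gamma p=p+2w$ for an edge $w$ at $p$, then $\rho r=\pm r$ for all $r\in\mathcal E(p,w)$. In both cases $\rho^2=1$.
\end{lemma}

\begin{proof}
The map $\gamma$ sends the points of $\Gamma(p+r)$ nearest to $p$ to those nearest to $\gamma p$. By Lemma~\ref{edges}, these are $p\pm r$ and $\gamma p\pm r$.
\end{proof}

\subsection{The orbit of a marked point}

Place the origin at $p\in S$. For each edge $w$ at $p$, choose $\gamma_w(x)=\rho_wx+2w$ in $\Gamma$. These elements and the stabilizer $\Gamma_p$ generate $\Gamma$. Let $\Lambda_p$ be the group generated by the edges at $p$, and let $\sigma_p$ be the point reflection in $p$.

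\begin{lemma}\label{orbit}
The reflection $\sigma_p$ normalizes $\Gamma$, and $\Gamma p=p+2\Lambda_p$.
\end{lemma}

\begin{proof}
The reflection commutes with $\Gamma_p$, and $\sigma_p\gamma_w\sigma_p(x)=\rho_wx-2w$. If $\rho_ww=w$, this map is $\gamma_w^{-1}$. Otherwise $\gamma_w$ fixes $w$. In that case choose $\gamma\in\Gamma$ with $\gamma(w)=-w$. Lemma~\ref{linear}, applied to the edge $-w$ at the point $w$, shows that all vectors of $\mathcal E(p,w)$ are eigenvectors of the linear part of $\gamma$. So this linear part commutes with $\rho_w$, and $\sigma_p\gamma_w\sigma_p=\gamma\gamma_w\gamma^{-1}$.

Thus the reflection in any point of $S$ permutes the orbits of $\Gamma$. By Lemma~\ref{edges}, both $\sigma_p$ and $\sigma_{p+w}$ preserve $\Gamma p$. Their composition is the translation by $2w$, so $\Gamma p$ is invariant under $2\Lambda_p$. The cells adjacent to $D_{p+2v}$, $v\in\Lambda_p$, again have centers in $p+2\Lambda_p$. By connectedness, $\Gamma p=p+2\Lambda_p$.
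\end{proof}

Write $\Lambda=\Lambda_p$. It is a lattice preserved by the linear parts of $\Gamma$, and $V_p$ is its Voronoi cell. By the proof of Lemma~\ref{polygons}, the polygons of $\Lambda$ at $p$ are those of $S$.

\begin{lemma}\label{eigen}
Every edge at $p$ is an eigenvector of every linear part of $\Gamma$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on $2\Lambda/4\Lambda\cong\Lambda/2\Lambda$, and $\Gamma_p$ acts trivially by Lemma~\ref{linear}. The element $\gamma_w$ acts by $g_w(x)=\rho_wx+w$. Conjugation by $\sigma_p$ shows that $g_{-w}=g_w$.

If $r\in\mathcal E(p,w)$, then $\gamma_w\gamma_{\rho_wr}$ sends $p$ to $2w+2r$. It follows that $g_wg_{-w}=1$, that $g_w$ and $g_r$ commute for two sides $w,r$ of a polygon, and that $g_wg_r=g_{w+r}$ if $w,r,-w-r$ are the sides of a triangle. These are defining relations for $\Lambda$, since the $2$-skeleton of its Delaunay tiling is simply connected. Therefore all the maps $g_w$ commute. So for \emph{any} two edges $w,r$ at $p$,
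\begin{equation}\label{mod2}
w-\rho_rw\equiv r-\rho_wr\pmod{2\Lambda}.
\end{equation}

Let $H$ be the eigenspace of $\rho_w$ containing $w$, and put $N=H^\perp$. We claim that if $y=y_H+y_N\in\Lambda$ and $y_H$ lies in the closed ball with diameter $[0,w]$, then $y_H\in\{0,w\}$.

Indeed, after subtracting an element of $\Lambda\cap N$, we may assume that $0$ is a nearest point of $\Lambda\cap N$ to $y_N$. The facet $Q(p,w)$ is cut out of its hyperplane by edges from $\mathcal E(p,w)$, and each of them lies in $H$ or in $N$. Hence $w/2+y_N\in Q(p,w)$. This point is at least as close to $0$ as to $y$, that is,
\[|w/2|^2+|y_N|^2\le|w/2-y_H|^2.\]
So $y_N=0$, and $y$ is a point of $\Lambda$ nearest to $w/2$. By Lemma~\ref{edges}, the claim follows.

Put $w'=\frac12(w-\rho_rw)$. The vector $\frac12(r-\rho_wr)$ is an orthogonal projection of $r$ to $H$ or to $N$, so modulo $\Lambda$ it lies in $N$. By \eqref{mod2}, $w'_H$ is the $H$-component of a point of $\Lambda$. Since $w'$ is an orthogonal projection of $w$, it lies on the sphere with diameter $[0,w]$, and $w'_H$ lies in the ball. By the claim, $|w'|^2=\langle w'_H,w\rangle$ equals $0$ or $|w|^2$. Thus $\rho_rw=\pm w$.
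\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Lemma~\ref{eigen}, the linear parts act trivially on $\Lambda_p/2\Lambda_p$. So for a neighbor $q=p+w$ we have $\Gamma q\subset q+2\Lambda_p$. Lemma~\ref{orbit} gives $\Lambda_q\subset\Lambda_p$, and by symmetry $\Lambda_q=\Lambda_p$. By connectedness, all cells $V_q$ are Voronoi cells of the same lattice $\Lambda$. Hence $S=\Lambda$, and $\Gamma q=q+2\Lambda$ for all $q\in\Lambda$.

Since $\Lambda$ is generated by common eigenvectors of the linear parts, it has a basis of such vectors. In this basis each element of $\Gamma$ is a change of signs followed by a translation from $2\ZZ^n$. This proves the last assertion of the theorem.

Conversely, suppose that $\Gamma p=p+2\Lambda$ for all $p\in\Lambda$. For $p,q\in\Lambda$ we have $2q-p\in\Gamma p$ and
\[|x-p|^2+|x-(2q-p)|^2=2|p-q|^2+2|q-x|^2.\]
Choosing $p$ and $x$ nearest to $q$ in their orbits, we obtain \eqref{crit} for the $2^n$ points of $\Lambda/\Gamma$.

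Finally, a noncompact space $A$ is exhausted by compact convex $n$-dimensional subsets, cut out by Busemann functions. Condition \eqref{crit} passes to these subsets, so $|X|\le2^n$. In the case of equality, all the large ones are weak boxes. In a compact weak box the edges span $\RR^n$ and have length at most $\diam X$, so every point is within $n\cdot\diam X$ of $X$. This would make $A$ bounded, a contradiction. \qed

\section{Disjoint extremal subsets}\label{sec:subsets}

Let $E_1,\dots,E_m$, $m\ge2$, be disjoint nonempty extremal subsets of a compact space $A$. They need not contain mutually critical points. We will choose points in at least $\sqrt m$ of them so that a weaker form of the volume argument applies.

Let $\mu$ be the normalized volume. Put
\[F(p)=\int h_p\,d\mu,\qquad c(p,q)=\max_{x\in A}\bigl(h_p(x)-h_q(x)\bigr).\]
The function $c$ satisfies the triangle inequality, $c(p,q)\ge|pq|^2$, and $F(q)\ge F(p)-c(p,q)$. Extremality is used only through the following property:
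\begin{equation}\label{proj}
\text{if $q$ is a nearest point of $E_j$ to $p$, then }c(p,q)=|pq|^2.
\end{equation}
It holds because $q$ is a critical point of $\dist_p$ whenever $p\notin E_j$.

\subsection{A tree of points}

The choice of radii below is borrowed from metric Ramsey theory \cite{BLMN}, and the penalized maxima are in the spirit of Ekeland's principle. Set
\[D=\lceil\log_2m\rceil,\quad T=\lceil\log_2D\rceil+1,\quad\delta=\frac1{2D},\quad\kappa=\frac\delta{100}.\]
A \emph{node} is a quadruple $(J,a,\rho,K)$, with $J\subset\{1,\dots,m\}$ and $a\in A$, such that for all $j\in J$ and $q\in E_j$,
\begin{equation}\label{node}
\dist(a,E_j)\le\rho,\qquad F(q)-F(a)\le Kc(a,q)+2\rho^2.
\end{equation}
For the root, take all indices, a maximum point $a$ of $F$, $\rho=\diam A$ and $K=0$. We now construct the children of a node with $|J|\ge2$. In each generation $|J|$ will be at least halved, and $K$ will increase by $2\delta$. So the depth is at most $D$, and $K+2\delta\le1$.

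Let $r(y)$ be the least radius of a closed ball about $y$ that meets more than half of the sets $E_j$, $j\in J$. This function is positive and $1$-Lipschitz. Let $b$ maximize
\[F(y)-(K+\delta)c(a,y)-4r(y)^2\]
on $E_J=\bigcup_{j\in J}E_j$. Testing with a point of $E_J$ nearest to $a$, we see that the maximum is at least $F(a)-18\rho^2$. Together with \eqref{node} and the triangle inequality, this gives, for all $y\in E_J$,
\begin{gather}
\delta c(a,b)+4r(b)^2\le20\rho^2,\qquad F(y)-F(b)\le Kc(b,y)+20\rho^2,\label{b1}\\
F(y)-F(b)\le(K+\delta)c(b,y)+4r(y)^2-4r(b)^2.\label{b2}
\end{gather}
Let $q_j$ maximize $G=F-(K+2\delta)c(b,\cdot)$ on $E_j$, and put $s_j=\max\{r(b),|bq_j|\}$. Projecting to $E_j$ and using \eqref{proj}, we get
\begin{equation}\label{G}
G(y)\le G(q_j)+2\dist(y,E_j)^2\qquad\text{for all }y\in A.
\end{equation}
Take $y=b$ here, and compare with \eqref{b2}. Since $r(q_j)\le2s_j$, we obtain
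\begin{equation}\label{cost}
\delta c(b,q_j)\le2\dist(b,E_j)^2+4r(q_j)^2-4r(b)^2\le18s_j^2.
\end{equation}
Comparing with \eqref{b1} instead, and using $\dist(b,E_j)^2\le41\rho^2/\delta$, we obtain
\begin{equation}\label{budget}
c(a,b)+c(b,q_j)\le56\rho^2/\delta^2,\qquad s_j\le7\rho/\delta.
\end{equation}

Put $B_j(t)=\{l\in J:|q_lq_j|\le\kappa^ts_j\}$. We claim that $|B_j(1)|\le|J|/2$. Otherwise $B_j(1)$ contains some $l$ with $\dist(b,E_l)\le r(b)$. Then \eqref{cost} gives $4r(q_l)^2\ge\delta s_l^2$. But $r(q_l)\le2\kappa s_j$ and $s_l\ge(1-\kappa)s_j$, which contradicts the choice of $\kappa$.

So the numbers $\log_2(|J|/|B_j(t)|)$, $t\ge1$, lie in $[1,D]$. They cannot more than double $T$ times in a row. Hence for some $t_j\in\{1,\dots,T\}$,
\begin{equation}\label{ramsey}
|B_j(t_j+1)|^{1/2}\ge|B_j(t_j)|\cdot|J|^{-1/2}.
\end{equation}
Put $R_j=\kappa^{t_j}s_j$. Go through $J$ in order of decreasing $R_j$, and select $j$ unless it lies in $B_l(t_l)$ for some $l$ already selected. The children are
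\[\bigl(B_j(t_j+1),\ q_j,\ \kappa R_j,\ K+2\delta\bigr),\qquad j\text{ selected}.\]
They satisfy \eqref{node}: if $l\in B_j(t_j+1)$ and $q\in E_l$, then $G(q)\le G(q_l)\le G(q_j)+2(\kappa R_j)^2$ by \eqref{G}.

For distinct selected $j,l$ we have $|q_jq_l|>\max\{R_j,R_l\}$, so the children have disjoint index sets. The selected sets $B_j(t_j)$ cover $J$. Summing \eqref{ramsey} and using induction, we see that the tree has at least $\sqrt m$ leaves. We identify a leaf $(\{j\},p,\rho,K)$ with its point $p$.

\subsection{Proof of Theorem~\ref{subsets}}

Each leaf $p$ is the end of a chain $a,b,q_j,\dots,p$ that starts at the root. For a point $y$ of such a chain, let $\theta_y$ be the sum of $c$ over the steps up to $y$, and put $g_y=h_y+\theta_y$. The functions $g_y$ are pointwise nondecreasing along each chain.

By \eqref{budget}, $\rho$ is at least halved in each generation, so the sum of $c$ along any chain below a node is at most $100\rho^2/\delta^2$. In particular, the leaves below the child with point $q_j$ are within $R_j/10$ of $q_j$. If $p$ is such a leaf and $p'$ lies below another child of the same node, then
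\begin{equation}\label{sep}
|pp'|\ge\tfrac45R_j\ge\tfrac45\kappa^Ts_j.
\end{equation}
Further, $c(b,p)\le\theta_p-\theta_b\le19s_j^2/\delta$ by \eqref{cost}, and $r(p)\le3s_j$. So \eqref{b2} gives
\[\int(g_p-g_b)\,d\mu=F(p)-F(b)+\theta_p-\theta_b\le56s_j^2/\delta.\]
The integrand is nonnegative, and $p$ has at most $D=1/(2\delta)$ ancestors. By Markov's inequality, there is a compact set of points $x$, of measure at least $\frac12$, on which $g_p-g_b\le56s_j^2/\delta^2$ for all ancestors of $p$ simultaneously.

Take such an $x$, put $\lambda=\kappa^{2T+2}$, and let $z$ be a $\lambda$-point of $[px]$. For another leaf $p'$, consider the last common ancestor of $p$ and $p'$. We have $g_{p'}\ge g_b$, so \eqref{comp} and \eqref{sep} give
\[\bigl(h_{p'}(z)+\lambda\theta_{p'}\bigr)-\bigl(h_p(z)+\lambda\theta_p\bigr)\ge(1-\lambda)|pp'|^2-56\lambda s_j^2/\delta^2>0.\]
Thus the sets of these points $z$ are disjoint for different leaves. Each has measure at least $\lambda^n/2$, so $\sqrt m\le2\lambda^{-n}$. This means that $D\le Cn\log^2(D+1)$, and hence $D\le Cn\log^2(n+1)$. \qed

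\begin{proof}[Proof of Corollary~\ref{betti}]
Let $\tilde M\to M$ be the covering with deck group $Z=H_1(M;\ZZ_2)$, and let $N$ be the quotient of $\tilde M\times\tilde M$ by the diagonal action of $Z$. Exchanging the factors defines an isometric involution of $N$. Its fixed set has $|Z|$ components, namely the images of the graphs of the elements of $Z$. They project to disjoint extremal subsets of the quotient of $N$ by this involution \cite[4.2]{PP}. Apply Theorem~\ref{subsets} in dimension $2n$.
\end{proof}

\section{Maximal finite subgroups}\label{sec:groups}

\subsection{Reduction to irreducible holonomy}

Let $W$ be a maximal proper rational subspace invariant under the holonomy. Then $\Gamma$ acts on $\RR^n/W$ as a crystallographic group $\Gamma_1$ with irreducible rational holonomy. For each class of maximal finite subgroups of $\Gamma_1$, choose a point $y$ fixed by a representative. The stabilizer $\Gamma_y$ acts crystallographically, with finite kernel, on the fiber over $y$.

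Every maximal finite subgroup of $\Gamma$ is conjugate to a maximal finite subgroup of one of these groups $\Gamma_y$. Hence
\[M(\Gamma)\le M(\Gamma_1)\cdot\max_yM(\Gamma_y).\]
By induction, it suffices to prove Theorem~\ref{groups} for irreducible holonomy, where $d=n$.

In an irreducible abelian group, no nontrivial element fixes a nonzero vector. In that case either $\Gamma$ is torsion-free, or all its maximal finite subgroups give extremal points. So $M(\Gamma)\le2^n$ for abelian holonomy.

From now on, the holonomy group $P$ is irreducible, $A=\RR^n/\Gamma$, and $m=M(\Gamma)\ge2$. Let $G_1,\dots,G_m$ represent the classes, and let $E_j\subset A$ be the image of the fixed space of $G_j$. By maximality, these closed sets are disjoint. If $q'$ is the orthogonal projection of $q\in\RR^n$ to the fixed space of $G_j$, then averaging $|gq-x|^2$ over $g\in G_j$ gives $c(\bar q,\bar q')\le|q-q'|^2$. So \eqref{proj} holds, and Section~\ref{sec:subsets} gives $\log m\le Cn\log^2(n+1)$.

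Scale so that the shortest translation has length $1$. Its $P$-orbit spans $\RR^n$, so $\diam A\le n$. Suppose that the fixed spaces of two distinct maximal finite subgroups are at distance $\varepsilon$. These subgroups generate an infinite group, and their elements move a suitable point by at most $2\varepsilon$. Two distinct products of at most $|P|$ such elements have the same linear part, so $4|P|\varepsilon\ge1$. By Minkowski's bound, $\log|P|\le Cn\log(n+1)$.

\subsection{Contraction in a Dirichlet domain}

With $F$ and $c$ as before, put $\hat h_p=h_p-\frac12F(p)$ and
\[e(p,q)=\max(\hat h_p-\hat h_q)=c(p,q)+\tfrac12\bigl(F(q)-F(p)\bigr)\ge\tfrac12|pq|^2.\]
This function satisfies the triangle inequality. Write $e(p,E)=\min_{q\in E}e(p,q)$.

We have $e\le\ell_0:=2n^2$. By the estimates above, there is a positive integer $L\le Cn\log(n+1)$ such that
\begin{equation}\label{bottom}
e(p,E_i)>8^{-L}\ell_0\qquad\text{whenever }p\in E_j,\ j\ne i.
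\end{equation}
The next lemma replaces \eqref{comp}. Here we use flatness.

\begin{lemma}\label{channel}
For $p\in E_i$ and $0<\lambda\le\frac12$, there are random points $x,z\in A$ with the following properties. The law of $x$ is $\mu$, the law of $z$ is at most $\lambda^{-n}\mu$, and for all $q\in A$,
\[\hat h_q(z)-\hat h_p(z)\ge(1-\lambda)e(q,E_i)+\lambda\bigl(\hat h_q(x)-\hat h_p(x)\bigr).\]
\end{lemma}

\begin{proof}
Lift $p$ to the fixed space $\Pi$ of $G_i$; its stabilizer is $G_i$. We use the same letters for points and their lifts. The Dirichlet domain $D_p$ is convex and $G_i$-invariant, so its centroid $o$ lies in $\Pi$. Put $s=(p+o)/2$, choose $x$ uniformly in $D_p$, and let $z=(1-\lambda)s+\lambda x\in D_p$. This contraction commutes with $G_i$, which proves the statements about the laws.

Choose the lift of $q$ nearest to $z$, and let $q'$ be its projection to $\Pi$. The function $\psi(y)=|y-q|^2-|y-p|^2$ is affine, and
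\[\psi(z)=h_q(z)-h_p(z),\qquad\psi(x)\ge h_q(x)-h_p(x),\qquad\psi(p)\ge|q-q'|^2.\]
Averaging the affine function $|y-q'|^2-|y-p|^2$ over $D_p$, we also get
\[\psi(o)=|q-q'|^2+|o-q'|^2-|o-p|^2\ge|q-q'|^2+F(q')-F(p).\]
Since $c(q,q')\le|q-q'|^2$, it follows that $\psi(s)\ge e(q,q')+\frac12(F(q)-F(p))$. Substitute this into $\psi(z)=(1-\lambda)\psi(s)+\lambda\psi(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{groups}}

Choose an integer $T$ with $\log(n+2)\le T\le C\log(n+2)$ and $2^T\ge L\log m$. Put $\tau=1/(8T)$ and $\ell_k=\tau^k\ell_0$.

We build a tree of depth $L$ with ordered children. A node of level $k$ is a triple $(J,b,\rho)$ such that $e(b,E_j)\le\rho\le\ell_k$ for all $j\in J$. The root has all indices, an arbitrary point $b$, and $\rho=\ell_0$.

Given a node of level $k<L$, choose $q_j\in E_j$ with $e(b,q_j)\le\rho$, and put $\rho_t=\ell_{k+1}(T+t)/(2T)$ for $0\le t\le T$. Start with $J'=J$. While $J'$ is nonempty, take any $j\in J'$ and put
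\[B(t)=\{l\in J':e(q_j,E_l)\le\rho_t\},\qquad u(t)=\log\bigl(|J|/|B(t)|\bigr).\]
\begin{itemize}
\item If $u(t+1)\ge u(t)/2$ for some $t<T$, add the child $(B(t),q_j,\rho_t)$ and remove $B(t+1)$ from $J'$.
\item Otherwise $u(T)\le2^{-T}\log m\le1/L$. Discard the children added so far, make $(B(T),q_j,\rho_T)$ the only child, and stop.
\end{itemize}
As in \eqref{ramsey}, the square roots of the sizes of the children add up to at least $\exp(-\frac1{2L})|J|^{1/2}$. By \eqref{bottom}, a node of level $L$ has a single index $i$, and its point lies in $E_i$. We identify the node with this point. The number $N$ of leaves is therefore at least $\sqrt m/2$.

A leaf $q$ below a node $(J,b,\rho)$ of level $k$ satisfies
\[e(b,q)\le\rho+2\ell_{k+1}\le2\ell_k.\]
Also $\rho_{t+1}-\rho_t=4\ell_{k+2}$. By the triangle inequality, if $q$ lies below one child of this node and the index $i$ belongs to a later child, then
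\begin{equation}\label{gap}
e(q,E_i)>2\ell_{k+2}.
\end{equation}

Take a leaf $p\in E_i$, and apply Lemma~\ref{channel} with $\lambda=\tau^3/8$. Consider the ancestor $(J,b,\rho)$ of $p$ at level $k$. The random variable
\[\xi=\hat h_p(x)-\hat h_b(x)+2\ell_k\]
is nonnegative and has mean at most $4\ell_k$. Moreover, $\hat h_q(x)-\hat h_p(x)\ge-\xi$ for all leaves $q$ below this ancestor. Put $\eta=\ell_{k+2}/2$. With probability at least $1-\tau$ we have $\lambda\xi<\eta$.

In that event, Lemma~\ref{channel} gives $\hat h_q(z)>\hat h_p(z)-\eta$ for all these leaves. By \eqref{gap}, it gives $\hat h_q(z)>\hat h_p(z)+\eta$ for the leaves below children that precede the one containing $p$. So the child containing $p$ can be read off from $z$. It is the first child that has a leaf $q$ for which $\hat h_q(z)$ exceeds the minimum over all leaves below the node by less than $\eta$.

Now choose $p$ uniformly among the leaves, and let $Y_k$ be its ancestor of level $k$. Denote entropy by $H$ and binary entropy by $H_2$. Conditionally on any value of $p$, the rule above recovers $Y_{k+1}$ from $(Y_k,z)$ with error probability at most $\tau$. As in Fano's inequality,
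\[H(Y_{k+1}\mid Y_k,z)\le H_2(\tau)+\tau H(Y_{k+1}\mid Y_k).\]
Indeed, one records whether an error occurred, and if so describes $Y_{k+1}$ using its distribution given $Y_k$. Summing over $k$, we get $H(p\mid z)\le LH_2(\tau)+\tau\log N$.

On the other hand, the density bound in Lemma~\ref{channel} shows that the mutual information of $p$ and $z$ is at most $n\log(1/\lambda)$. Hence
\[(1-\tau)\log N\le n\log(1/\lambda)+LH_2(\tau)\le Cn\log(8T),\]
where we used $L\le CnT$. Thus $\log m\le Cn\log\log(n+2)$. \qed

\section{Comments and open questions}

Theorem~\ref{main} is sharp, but I do not expect Theorems~\ref{subsets} and \ref{groups} to be. The conjecture $M(\Gamma)\le2^n$ remains open, and the arguments above do not even give a bound of the form $C^n$. By Section~\ref{sec:groups}, it would be enough to treat irreducible nonabelian holonomy.

Products of cubes and tori suggest a stronger question. Do disjoint nonempty extremal subsets of a compact nonnegatively curved $n$-dimensional Alexandrov space always satisfy
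\[\sum_j2^{\dim E_j}\le2^n\,?\]
A positive answer would imply Lebedeva's conjecture. By the proof of Corollary~\ref{betti}, it would also give the optimal bound $b_1(M;\ZZ_2)\le n$.

\end{document}
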